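# Vortices at Corners and Boundary Singularities in Surface Superconductivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the surface superconductivity regime, the Ginzburg–Landau order parameter lives in a boundary layer of thickness $\varepsilon$ and has of order $\varepsilon^{-2}$ vortices, which energy expansions do not locate. We prove that these vortices detect the singularities of the boundary, for every applied field in the regime. A corner of any opening angle has at least $cr^2/\varepsilon^2$ vortices within distance $r$, for all $r$ from order $\varepsilon$ to order one. A positive fraction of the vortices lies in every neighborhood of every point where the boundary is not real-analytic. The vortices can gather into a single giant vortex only if the sample is a disc. The proofs rest on two-sided Gaussian bounds for the order parameter and on a potential-theoretic limit problem for its logarithm.

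## 1. Introduction

A magnetic field enters a type-II superconductor through vortices, the zeros of the order parameter around which its phase winds. Above the second critical field the bulk turns normal, and only a thin superconducting layer remains along the surface. The vortices survive this transition, because the phase of the layer still winds by an amount comparable to the total flux. Most of them, however, lie where the order parameter is too small to affect the energy. This paper shows that their position is tied to the regularity of the boundary.

### 1.1. Ginzburg–Landau theory

We consider an infinite wire of cross section $\Omega\subset\mathbb R^2$, with Ginzburg–Landau (GL) parameter $\kappa$, in an axial field of intensity $b\kappa^2$. With $\varepsilon=b^{-1/2}\kappa^{-1}$, the free energy is

$$
\mathcal E_\varepsilon[\psi,\mathbf A]=\int_\Omega\Big\{\Big|\Big(\nabla+\frac{i\mathbf A}{\varepsilon^2}\Big)\psi\Big|^2-\frac{2|\psi|^2-|\psi|^4}{2b\varepsilon^2}\Big\}+\frac1{\varepsilon^4}\int_{\mathbb R^2}|\operatorname{curl}\mathbf A-1|^2. \tag{1.1}
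$$

It is minimized over $\psi\in H^1(\Omega)$ and $\mathbf A\in H^1_{\rm loc}(\mathbb R^2;\mathbb R^2)$ with $\operatorname{curl}\mathbf A-1\in L^2$. We write $(\psi^{\rm GL},\mathbf A^{\rm GL})$ for any minimizer and study the limit $\varepsilon\to0$.

### 1.2. Sample with corners

**Assumption 1.** The domain $\Omega$ is bounded, simply connected and Lipschitz. Its boundary is a finite union of closed $C^\infty$ arcs. It is smooth outside a finite, possibly empty, set $\Sigma$ of *corners*, whose interior angles lie in $(0,2\pi)\setminus\{\pi\}$.

### 1.3. Critical fields and vortices

Surface superconductivity corresponds to

$$
1<b<\Theta_0^{-1}, \tag{1.2}
$$

where $\Theta_0\simeq0.59$ is the bottom of the spectrum of the Neumann magnetic Laplacian with unit field on a half-plane [FH]. We fix such a $b$ throughout. For the distribution of vortices at lower fields we refer to [SS].

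For smooth samples, Correggi and Rougerie [CR1, CR2] proved Pan's conjecture [Pa] that $|\psi^{\rm GL}|$ follows a one-dimensional profile in the boundary layer. In particular, the layer contains no vortex. They also showed that the winding number along $\partial\Omega$ is $|\Omega|/(2\pi\varepsilon^2)$ to leading order.

Correggi and Giacomelli [CG1, CG2] extended the energy asymptotics to samples with corners. They proved that $\psi^{\rm GL}$ does not vanish on $\partial\Omega$ at distance at least $C\varepsilon|\log\varepsilon|$ from $\Sigma$, leaving the neighborhood of the corners undecided. In [CG3] they computed the energy of an almost flat corner to leading order, using a trial state without zeros. Their conjectured formula for general angles fails near $b=\Theta_0^{-1}$ [CGK]. For corner states at higher fields, see [BNF, KS].

Little is known about where the vortices are. In a disc there are solutions near the third critical field with a single *giant vortex* at the center [BPT]. For general smooth samples near that field there is a formal analysis [BS], and for mesoscopic squares there are computed patterns [Ch]. We know of no rigorous result that locates vortices of minimizers in the range (1.2).

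## 2. Main Results

We write $d$ for the distance to the boundary and $B(x,r)$ for a disc. The positive constants $c,C$ may change from line to line. They depend only on $\Omega$ and $b$, unless indicated otherwise.

### 2.1. Counting vortices

Let $\mathbf j=\operatorname{Im}\big(\overline{\psi^{\rm GL}}(\nabla+i\varepsilon^{-2}\mathbf A^{\rm GL})\psi^{\rm GL}\big)$ be the current. For small $\varepsilon$, the field $\mathbf j/|\psi^{\rm GL}|^2$ is locally integrable in $\Omega$ (see §3.1). The *vorticity* is the distribution

$$
\nu_\varepsilon:=\operatorname{curl}\mathbf A^{\rm GL}-\varepsilon^2\operatorname{curl}\frac{\mathbf j}{|\psi^{\rm GL}|^2}.
$$

It is supported on the zero set of $\psi^{\rm GL}$. Where the zeros $a$ are isolated, $\nu_\varepsilon=2\pi\varepsilon^2\sum_a n_a\delta_a$. Here $n_a$ is the winding number around $a$ in the clockwise direction, which is the one favored by the applied field. For an open set $V$ we put

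$$
\mathcal N_\varepsilon(V):=\frac1{2\pi\varepsilon^2}\sup\big\{\langle\nu_\varepsilon,\phi\rangle:\ \phi\in C_c^\infty(V\cap\Omega),\ 0\le\phi\le1\big\}.
$$

If the zeros in $V\cap\Omega$ are isolated, this is the sum of their positive degrees. A lower bound on $\mathcal N_\varepsilon$ therefore cannot be met by antivortices.

### 2.2. Main results

Assumption 1 and (1.2) are in force in all statements. The first result answers the question of whether corners carry vortices.

**Theorem 2.1 (Vortices at corners).** *There is $c>0$ such that, for every corner $y\in\Sigma$ and every minimizer,*

$$
\mathcal N_\varepsilon\big(B(y,r)\big)\ \ge\ c\,\frac{r^2}{\varepsilon^2}\qquad\text{whenever}\quad \frac\varepsilon c\le r\le c .
$$

The right side has the order of the number of flux quanta through $B(y,r)$. For $r=\varepsilon/c$, the theorem places vortices at distance $O(\varepsilon)$ from the vertex. Thus the absence of vortices from the boundary layer, known for smooth samples, fails at every corner, whether convex or re-entrant and however flat.

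On the macroscopic scale, much weaker singularities have the same effect.

**Theorem 2.2 (Vortices at non-analytic points).** *Let $y\in\partial\Omega$, and suppose that $\partial\Omega$ is not a real-analytic arc in any neighborhood of $y$. Then, for every $r>0$ and every choice of minimizers,*

$$
\liminf_{\varepsilon\to0}\ \varepsilon^2\,\mathcal N_\varepsilon\big(B(y,r)\big)>0 .
$$

A Baire-generic $C^\infty$ curve is nowhere analytic. For such a sample, every neighborhood of every boundary point contains a positive fraction of the vortices.

**Theorem 2.3 (Giant vortices).** *Let $Z=\{a_1,\dots,a_k\}\subset\overline\Omega$. Suppose that, along some sequence $\varepsilon\to0$ and for every $r>0$,*

$$
\varepsilon^2\mathcal N_\varepsilon\big(\{x:\operatorname{dist}(x,Z)>r\}\big)\to0 .
$$

*Then $\Omega$ is a quadrature domain: there are $m_i\ge0$ such that $\int_\Omega H=\sum_i m_iH(a_i)$ for every $H$ harmonic near $\overline\Omega$. If $k=1$, then $\Omega$ is a disc centered at $a_1$.*

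These results follow from a description of the order parameter outside the boundary layer. Its first part replaces the exponential Agmon estimate [FH] by a Gaussian one and shows that the Gaussian rate is the true one.

**Theorem 2.4 (Gaussian decay and limit vorticity).**

*(i) For small $\varepsilon$, every minimizer satisfies $|\psi^{\rm GL}|\le Ce^{-cd^2/\varepsilon^2}$ in $\Omega$. If $y\in\partial\Omega\setminus\Sigma$ has inward normal $\mathbf n$, and $C\varepsilon\le r\le c\min\{1,\operatorname{dist}(y,\Sigma)\}$, then*

$$
\sup_{B(y+r\mathbf n,\,4r/5)}|\psi^{\rm GL}|\ \ge\ e^{-Cr^2/\varepsilon^2}.
$$

*(ii) Every sequence of minimizers with $\varepsilon\to0$ has a subsequence along which*

$$
\varepsilon^2\log|\psi^{\rm GL}|\to u\ \text{ in }L^1_{\rm loc}(\Omega),\qquad \nu_\varepsilon\to1+\operatorname{div}(\lambda\nabla u)\ \text{ in }\mathcal D'(\Omega),
$$

*for some measurable $\lambda:\Omega\to[-1,1]$. Extended by zero, $u$ solves $\Delta u=\sigma-1_\Omega$ in $\mathbb R^2$, where $\sigma$ is a nonnegative measure on $\Omega$.*

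In particular, $\sigma$ has the same exterior logarithmic potential as the sample. Measures of this kind are studied in the theory of quadrature domains and mother bodies [Sa, Gu].

**Remark 2.1 (Scope).** Minimality is used only through the GL equations and the nonnegativity of the second variation in $\psi$. The results therefore hold for all stable critical points. The constant in Theorem 2.1 is not explicit. We do not identify $u$ in general, and we do not prove that $\lambda\equiv1$ or that the converse of Theorem 2.2 holds. We also make no claim about the value of the corner energy of [CG2, CG3].

Section 3 sets up the scaling limits and outlines the argument. The proofs are in Section 4, and three auxiliary lemmas are in Appendix A.

## 3. Mathematical Setting and Preliminaries

### 3.1. Rescaled equations

Put $\mu=1/b\in(\Theta_0,1)$ and $\nabla^\perp=(-\partial_2,\partial_1)$. Given a length $\ell$, set

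$$
\psi(x)=\psi^{\rm GL}(\ell x),\quad \mathbf A(x)=\ell^{-1}\mathbf A^{\rm GL}(\ell x),\quad N=\ell^2/\varepsilon^2,\quad D=\nabla+iN\mathbf A,\quad h=\operatorname{curl}\mathbf A .
$$

In the rescaled domain, the GL equations read

$$
-D^2\psi=\mu N(1-|\psi|^2)\psi,\qquad \nabla^\perp h=\varepsilon^2\operatorname{Im}(\bar\psi D\psi), \tag{3.1}
$$

with the magnetic Neumann condition for $\psi$. Moreover $|\psi|\le1$, $h\in H^1_{\rm loc}(\mathbb R^2)$, and $h=1$ outside the domain [FH]. We refer to the choice $\ell=\varepsilon$, for which $N=1$, as *microscopic units*.

In a local Coulomb gauge, (3.1) is an analytic elliptic system, so $\psi$ is real-analytic in the interior [Mo]. For small $\varepsilon$ it is not identically zero, by (4.2) below. Along a generic direction, Weierstrass preparation writes $\psi$ locally as a nonvanishing factor times a monic polynomial. Each root contributes at most $\pi$ to the variation of the argument along a line. Using two such directions, we see that

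$$
\mathbf q:=N^{-1}\operatorname{Im}(D\psi/\psi)
$$

is locally integrable. The rescaled vorticity is $h-\operatorname{curl}\mathbf q$.

**Lemma 3.1 (A priori bounds).** *In microscopic units, $\|h-1\|_{L^2(B(x,1))}\le C\varepsilon$ for every $x\in\mathbb R^2$. If $0<\tau\le1$ and $x$ is a point of the domain with $d(x)\ge\tau$, then*

$$
|h(x)-1|\le C_\tau\varepsilon,\qquad |D\psi(x)|\le C_\tau\sup_{B(x,\tau/2)}|\psi|,\qquad |\psi(x)|\le C_\tau\|\psi\|_{L^2(B(x,\tau))}.
$$

*Proof.* Testing (3.1) with $\chi^2\bar\psi$, for a real Lipschitz function $\chi$, gives

$$
\int|D(\chi\psi)|^2\le\int\big(|\nabla\chi|^2+\mu\chi^2\big)|\psi|^2 . \tag{3.2}
$$

Hence $\|\nabla h\|_{L^2(B(x,1))}\le C\varepsilon^2$ for all $x$. Any unit disc is joined to the exterior, where $h=1$, by a chain of $O(1/\varepsilon)$ overlapping unit discs. The Poincaré inequality then gives the first bound.

In the Coulomb gauge on $B(x,\tau)$, the potential is bounded by $C_\tau$. The bounds on $\psi$ and $D\psi$ are then interior estimates for a linear elliptic equation with bounded coefficients. They give $|\nabla h|\le C_\tau\varepsilon^2$ near $x$, and hence the pointwise bound on $h$. ∎

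### 3.2. Scaling limits

A *scaling sequence* is a sequence of minimizers with $\varepsilon_n\to0$, rescaled by lengths $\ell_n$ in one of two ways.

- Either $\ell_n=1$, and the limit domain is $\Omega_\infty=\Omega$.
- Or the origin is a corner of angle $\beta$, with $\ell_n\to0$ and $\ell_n/\varepsilon_n\to\infty$. Then $\Omega_\infty$ is the infinite sector $W_\beta$.

In both cases $N\to\infty$. We write $u_n=N^{-1}\log|\psi_n|$ and $\nu_n=h_n-\operatorname{curl}\mathbf q_n$.

**Definition 3.1.** Let $\Omega_\infty$ be $\Omega$ or a sector $W_\beta$ with $0<\beta<2\pi$, the half-plane included. A pair $(u,Y)$ is *admissible* if:

- **(a)** $u+|x|^2/4$ is subharmonic, so that $\sigma:=\Delta u+1$ is a nonnegative measure;
- **(b)** $u\le-cd^2$, and $\int_{B(x,3d(x)/4)}|u|\le Cd(x)^4$ for all $x\in\Omega_\infty$;
- **(c)** $Y=\theta\nabla u$ for a measurable $\theta$ with $0\le\theta\le2$.

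By the Riesz decomposition, (a) and (b) imply

$$
\sigma\big(B(x,d(x)/2)\big)\le Cd(x)^2,\qquad \int_{B(x,d(x)/2)}|\nabla u|\le Cd(x)^3 . \tag{3.3}
$$

Summing over Whitney squares gives, for small $\delta$,

$$
\int_{\{d<\delta\}\cap B(0,R)}\big(|u|+|\nabla u|\big)\le C_R\,\delta^2 . \tag{3.4}
$$

The cutoff $\eta_\delta=\min\{1,(d/\delta-1)_+\}$ therefore produces no boundary term as $\delta\to0$. Consequently, the extension of $u$ by zero satisfies

$$
\Delta u=\sigma-1_{\Omega_\infty}\quad\text{in }\mathbb R^2. \tag{3.5}
$$

Admissibility is preserved under blow-up at smooth boundary points. Indeed, by (a) and (b), the functions $r_k^{-2}u(y_k+r_k\,\cdot)$ are precompact in $W^{1,1}_{\rm loc}$. The rescaled factors $\theta$ converge weakly-$*$ along a subsequence.

### 3.3. Sketch of the proof

We show that every scaling sequence converges, along a subsequence, to an admissible pair, with limit vorticity

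$$
\nu=\sigma-\operatorname{div}Y .
$$

Property (a) comes from a Carleman estimate, and (b) comes from the Gaussian bounds. The Gaussian decay also makes the nonlinear terms exponentially small in $N$. This lets us continue $\psi$ holomorphically along lines to a distance independent of $N$. The growth of the continuation bounds the winding of $\psi$, which yields (c).

If $\psi$ were a holomorphic or antiholomorphic function times a Gaussian, Jensen's formula would identify $\sigma$ with the vorticity. The field $Y$ measures the defect in this identity, and it points in the direction in which $u$ increases. Where $\nu\le0$ we have $\operatorname{div}Y\ge\sigma\ge0$. The flux created by $\sigma$ would have to flow uphill to the boundary, but (3.4) lets no flux cross the boundary. Hence $\sigma=0$, and $u$ solves

$$
\Delta u=-1,\qquad u=|\nabla u|=0\ \text{ on the boundary}.
$$

This overdetermined problem has no solution near a corner or a non-analytic point.

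Several of the tools are classical. Gaussian decay for linear magnetic operators is studied in [Er, Na]. The holomorphic continuation uses Lewy's method [Le]. The idea of controlling zeros by complex growth comes from the study of nodal sets [DF, Ze]. A similar overdetermined problem explains why corners and other boundary singularities scatter waves [BPS, SaSh].

## 4. Proofs

### 4.1. Gaussian upper bound

**Proposition 4.1.** *In microscopic units, $|\psi|\le Ce^{-cd^2}$ for small $\varepsilon$.*

*Proof.* Let $M(T)=\sup_{\{d\ge T\}}|\psi|$.

*Step 1: initial decay.* Given $x_0$, take $R=d(x_0)-1$ and $\chi=(e^{-\gamma|x-x_0|}-e^{-\gamma R})_+$. Combine (3.2) with Lemma 3.1 and the inequality $\int|Dv|^2\ge\int h|v|^2$, valid for compactly supported $v$. This gives

$$
(1-\mu-C\varepsilon)\int\chi^2|\psi|^2\le2\gamma^2\int\chi^2|\psi|^2+C\gamma^2R^2e^{-2\gamma R}.
$$

For small fixed $\gamma$, Lemma 3.1 shows that $M(T)\to0$ as $T\to\infty$, uniformly in $\varepsilon$.

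*Step 2: improvement.* Let $T,R\ge1$, suppose $M(T)\le M\le1$, and take a point with $d\ge T+R+1$ as the origin. In $B(0,R)$ we have $|\psi|+|D\psi|\le CM$ and $|\nabla h|\le CM^2$. Put $h_0=h(0)$ and use the radial gauge

$$
\mathbf A=\tfrac12h_0x^\perp+\mathbf a,\qquad \mathbf a(x)=x^\perp\int_0^1\tau\,\big(h(\tau x)-h_0\big)\,d\tau .
$$

Then $|\mathbf a|+|\operatorname{div}\mathbf a|\le CR^2M^2$. By (3.1), the angular mean $\psi_0$ of $\psi$ satisfies

$$
|L\psi_0|\le CR^4M^3,\qquad L:=-\Delta+\tfrac14h_0^2|x|^2-\mu .
$$

We have $Le^{-h_0|x|^2/4}=(h_0-\mu)e^{-h_0|x|^2/4}$, and $h_0$ is close to $1$. For a large constant $K$, the positive functions

$$
w_\vartheta=e^{\vartheta|x|^2}+Ke^{-h_0|x|^2/4},\qquad \vartheta\in\{0,\tfrac18\},
$$

therefore satisfy $Lw_\vartheta\ge1$. In particular $L$ obeys the maximum principle, and

$$
|\psi_0|\le Me^{-R^2/8}w_{1/8}+CR^4M^3w_0\quad\text{in }B(0,R).
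$$

Evaluating at the origin gives

$$
M(T+R+1)\le C\big(Me^{-R^2/8}+R^4M^3\big). \tag{4.1}
$$

*Step 3: iteration.* Take $M=e^{-\Lambda}$ and $R=4\sqrt\Lambda$. For large $\Lambda$, the right side of (4.1) is at most $e^{-2\Lambda}$. Starting from Step 1, we obtain $M(T_k)\le e^{-2^k\Lambda_0}$ with $T_k\le C2^{k/2}$. This proves the claim. ∎

### 4.2. Gaussian lower bound

**Proposition 4.2.** *The lower bound in Theorem 2.4(i) holds.*

*Proof.* We use microscopic units, with $R=r/\varepsilon$, $y=0$ and $\mathbf n=(0,1)$. If $c$ in the statement is small enough, the domain is given in $B(0,10R)$ by $x_2>g(x_1)$, where $|g|\le x_1^2/(4R)$ and the curvature is $O(\varepsilon)$.

*Step 1: mass near the boundary.* Since $\mu>\Theta_0$, there are $R_0$ and $v\in C_c^\infty(B(0,R_0))$ such that

$$
\int_{\{x_2>0\}}\big(|(\nabla+\tfrac i2x^\perp)v|^2-\mu|v|^2\big)<0 .
$$

Move $v$ by a rigid motion to a boundary point $y'$ with $|y'|\le R$, and use the Coulomb gauge on $B(y',R_0)$. By Lemma 3.1, the potential differs from $\frac12(x-y')^\perp$ by $O(\varepsilon)$ in $L^2$. The domain differs from a half-disc by a set of area $O(\varepsilon)$. Hence $\int(|Dv|^2-\mu|v|^2)\le-c$.

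The second variation of the energy gives $\int(|Dv|^2-\mu|v|^2+3\mu|\psi|^2|v|^2)\ge0$. It follows that

$$
\int_{B(y',R_0)}|\psi|^2\ge c. \tag{4.2}
$$

Since $|\psi|\le1$, we can fix a small $\tau>0$ such that half of this lower bound is carried by $\{d\ge4\tau\}$.

*Step 2: a tangent disc.* Let $x_0=(0,R)$ and $p(x)=R-|x-x_0|$. The domain contains the disc $B((0,2R),2R)$. Therefore

$$
d\ge\max\{p,\ |x|^2/(4R)\}\quad\text{on }B(x_0,R).
$$

Proposition 4.1 and Lemma 3.1 then give

$$
\int_{\{\tau\le p\le2\tau\}}\big(|\psi|^2+|D\psi|^2\big)\le C\sqrt R . \tag{4.3}
$$

For points of the domain with $|x|\le R/2$ we also have $p\ge d-2x_1^2/R$. The strip $|x_1|\le\sqrt{\tau R/2}$ contains at least $c\sqrt R$ disjoint discs $B(y',R_0)$, provided $R$ is large. By Step 1,

$$
\int_{\{3\tau\le p\le R/4\}}|\psi|^2\ge c\sqrt R . \tag{4.4}
$$

*Step 3: Carleman estimate.* The weight $\varphi=Kp^2$ satisfies $\Delta\varphi\ge K$ on $\{0\le p\le R/3\}$. Let $\chi$ be supported in $\{\tau\le p\le R/3\}$ and equal to $1$ on $\{2\tau\le p\le R/4\}$, with derivatives bounded independently of $R$. Since $|D^2\psi|\le|\psi|$, Lemma A.1 gives, for large $K$,

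$$
\|e^\varphi\chi\psi\|_2\le\|e^\varphi[D^2,\chi]\psi\|_2 .
$$

By (4.3), (4.4) and Lemma 3.1,

$$
ce^{9K\tau^2}R^{1/4}\le Ce^{4K\tau^2}R^{1/4}+CRe^{KR^2}\sup_{\{p\ge R/5\}}|\psi| ,
$$

with $c,C$ independent of $K$. Fixing $K$ large absorbs the first term on the right and proves the claim. ∎

### 4.3. Complex extension

Fix a scaling sequence. We drop the index $n$ where no confusion is possible. By Proposition 4.1 and Lemma 3.1, near each compact set $K\subset\Omega_\infty$ we have, for large $n$,

$$
|\psi|+|D\psi|+|\nabla h|\le e^{-c_KN},\qquad h\to1\ \text{uniformly}. \tag{4.5}
$$

**Lemma 4.1.** *Let $0<\delta\le\delta_K$, let $n$ be large depending on $K$ and $\delta$, and let $x_0\in K$. There is a gauge on $B(x_0,10\delta)$ in which $|\mathbf A|\le C\delta$ and the following holds. For each unit vector $e$, the function $\psi$ extends holomorphically along the lines parallel to $e$, to the points $x+iye$ with $|x-x_0|<4\delta$ and $|y|<4\delta$. The extension is bounded by $1$, and*

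$$
|\psi(x+iye)|\le Ce^{CN\delta|y|}\sup\big\{|\psi(x')|:\ \operatorname{dist}\big(x',\,x+[-|y|,|y|]e^\perp\big)\le N^{-1/2}\big\}. \tag{4.6}
$$

*The constant $C$ is independent of $K$ and $\delta$.*

*Proof.* Take $x_0=0$ and $e=(1,0)$. Choose $\mathbf A=\frac12h(0)x^\perp+\mathbf a$ with $\mathbf a=\nabla^\perp\zeta$, where $\Delta\zeta=h-h(0)$ in $B(0,10\delta)$ and $\zeta=0$ on its boundary. By (4.5), $\mathbf a$ is exponentially small in $C^1$.

With $\tilde\psi=\bar\psi$, the triple $W=(\psi,\tilde\psi,\mathbf a)$ solves

$$
\begin{aligned}
\Delta\psi&=-2iN\mathbf A\cdot\nabla\psi+\big(N^2\mathbf A\cdot\mathbf A-\mu N(1-\psi\tilde\psi)\big)\psi,\\
\Delta\mathbf a&=\varepsilon^2\Big(\tfrac1{2i}(\tilde\psi\nabla\psi-\psi\nabla\tilde\psi)+N\mathbf A\psi\tilde\psi\Big),
\end{aligned}
$$

together with the conjugate equation for $\tilde\psi$. This system has the form $\Delta W=\mathcal F(x_1,x_2,W,\partial_1W,\partial_2W)$ with $\mathcal F$ a polynomial.

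Treating $x_1$ as a parameter, consider the semilinear wave equation in $(x_2,y)$

$$
\partial_2^2\mathcal W-\partial_y^2\mathcal W=\mathcal F(x_1+iy,x_2,\mathcal W,-i\partial_y\mathcal W,\partial_2\mathcal W),\qquad \mathcal W|_{y=0}=W,\quad\partial_y\mathcal W|_{y=0}=i\partial_1W .
$$

We keep the names $\psi,\tilde\psi,\mathbf a$ for the components of $\mathcal W$. Fix a characteristic triangle of height less than $4\delta$. Let $m(y)$ be the supremum of $N\delta|\psi|+|\partial_2\psi|+|\partial_y\psi|$ on its slice at height $y$.

Assume $N\delta^2\ge1$. As long as $|\psi|,|\tilde\psi|\le1$ and $|\mathbf a|\le\delta$, the right side of the equation for $\psi$ is at most $CN\delta\,m(y)$. Integration along characteristics and Gronwall's lemma give

$$
m(y)\le Cm(0)e^{CN\delta|y|}. \tag{4.7}
$$

The same bound holds for $\tilde\psi$. If $\delta_K^2$ is small compared with $c_K$, then (4.5) and (4.7) keep $\psi$, $\tilde\psi$ and their first derivatives exponentially small. The wave equation for $\mathbf a$ then keeps $\mathbf a$ exponentially small in $C^1$. So the solution exists on the whole triangle, and it is smooth in all variables.

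The function $(\partial_1+i\partial_y)\mathcal W$ solves the linearized homogeneous wave equation. It vanishes at $y=0$. Its $y$-derivative there equals $i(\Delta W-\mathcal F)=0$. It therefore vanishes identically, and $\mathcal W$ is holomorphic in $x_1+iy$.

Finally, Lemma 3.1 gives $|D\psi(x)|\le C\sqrt N\sup_{B(x,N^{-1/2})}|\psi|$, so (4.6) follows from (4.7). ∎

### 4.4. Convergence to an admissible pair

**Proposition 4.3.** *Every scaling sequence has a subsequence and an admissible pair $(u,Y)$ such that $u_n\to u$ in $L^1_{\rm loc}(\Omega_\infty)$ and $\nu_n\to\sigma-\operatorname{div}Y$ in $\mathcal D'(\Omega_\infty)$.*

*Proof.* By compactness of $\Gamma$-convergence [DM], there are a subsequence and an upper semicontinuous $u:\Omega_\infty\to[-\infty,0]$ such that

$$
\limsup_n\sup_Ku_n\le\sup_Ku\quad(K\text{ compact}),\qquad \liminf_n\sup_Ou_n\ge\sup_Ou\quad(O\text{ open}). \tag{4.8}
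$$

By upper semicontinuity, the first inequality persists if $K$ is replaced on the left by its $N^{-1/2}$-neighborhood.

*Step 1: property (a).* We claim that if $\phi$ is a quadratic polynomial and $u+\phi$ has a finite local maximum at $x_0$, then $\Delta\phi\le1$. Suppose that $\Delta\phi>1$. Subtracting a small multiple of $|x-x_0|^2$, we may assume that the maximum is strict and that the Hessian of $\phi$ is invertible.

Assume first that $\nabla\phi(x_0)\ne0$. Let $\chi$ be a cutoff equal to $1$ near $x_0$, with small support. Apply Lemma A.1 in microscopic units with $\varphi=N\phi$. In these units $\Delta\varphi=\Delta\phi$ and $|\nabla\varphi|\ge c\sqrt N$, while $|D^2\psi|\le|\psi|$ and $h\to1$. For large $n$ we obtain

$$
\|e^{N\phi}\chi\psi\|_2\le N^C\sup_{\operatorname{supp}\nabla\chi}e^{N\phi}\big(|\psi|+|D\psi|\big).
$$

Take logarithms, divide by $N$, and use (4.8) and Lemma 3.1. The result is $(u+\phi)(x_0)\le\max_{\operatorname{supp}\nabla\chi}(u+\phi)$, contradicting strictness.

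Now assume that $\nabla\phi(x_0)=0$. For small $\xi$, the function $u+\phi(\cdot-\xi)$ attains its maximum over a fixed small closed disc at an interior point. By the previous case, this point is $x_0+\xi$. Thus $u(x)-u(x')\le C|x-x'|^2$ for all $x,x'$ near $x_0$, and $u$ is constant there. Then $\phi$ has a local maximum at $x_0$, which is impossible.

The claim says that $u+|x|^2/4$ is a viscosity subsolution of Laplace's equation. Hence it is subharmonic or identically $-\infty$. Proposition 4.2 excludes the second alternative.

*Step 2: property (b).* The upper bound follows from Proposition 4.1. Given $x$, there is a smooth boundary point $y$ with $|x-y|\le Cd(x)$ whose distance to the corners is at least $cd(x)$. Proposition 4.2, with $r$ a small multiple of $d(x)$, gives a point $x'$ with

$$
|x'-x|\le Cd(x),\qquad d(x')\ge cd(x),\qquad u(x')\ge-Cd(x)^2 .
$$

Join $x'$ to $x$ by a chain of boundedly many interior discs of radius comparable to $d(x)$. Since $u\le0$ and $\Delta u\ge-1$, the sub-mean value inequality along this chain gives the integral bound in (b).

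*Step 3: convergence in $L^1_{\rm loc}$.* Let $Q=x+[-r,r]^2$ with $r$ small, and apply Lemma 4.1 with $x_0=x$ and $\delta=r$. Along both coordinate directions, $N^{-1}\log|\psi|$ is bounded on the extension by a number $M_n\le0$ with

$$
\limsup_nM_n\le\sup_{\overline B(x,8r)}u+Cr^2 .
$$

Apply Lemma A.2(i) on the horizontal line through a maximum point of $u_n$ in $Q$, and then on every vertical line. This gives

$$
\frac1{|Q|}\int_Q(M_n-u_n)\le C\big(M_n-\sup_Qu_n\big).
$$

By (4.8), the $u_n$ are bounded in $L^1_{\rm loc}$. Using also the sub-mean value inequality for $u$, we find

$$
\limsup_n\frac1{|Q|}\int_Q|u_n-u|\le C\Big(\sup_{\overline B(x,8r)}u-u(x)+r^2\Big).
$$

Integrate in $x$ over a compact set. For fixed $r$ the averages on the left are uniformly bounded, so the reverse Fatou lemma applies. As $r\to0$, the integral of the right side tends to zero by monotone convergence. Hence $u_n\to u$ in $L^1_{\rm loc}$.

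*Step 4: the phase.* Fix $x_0$, a small $\delta$, a unit vector $e$, and $0\le\chi\in C_c^\infty(B(x_0,\delta))$. In the gauge of Lemma 4.1,

$$
\mathbf q_n\cdot e=N^{-1}\operatorname{Im}(\partial_e\psi/\psi)+O(\delta).
$$

Apply Lemma A.2(ii) on each line parallel to $e$, with $M=0$, and integrate over the lines. After averaging over the point $x_1$ in that lemma, the last term is at most $C_\chi y$ by Step 3. Using (4.6), (4.8) and Step 3, we obtain for $0<y<\delta$

$$
\limsup_n\Big|\int\chi\,\mathbf q_n\cdot e\Big|\le\int\chi(x)\Big(\frac{\sup_{|s|\le y}u(x+se^\perp)-u(x)}{y}+C\delta\Big)dx+C_\chi y .
$$

The function $u$ is absolutely continuous on almost every line. So, for almost every $x$, the quotient is at most the larger of the averages of $|\partial_{e^\perp}u|$ over $x+[0,y]e^\perp$ and $x+[-y,0]e^\perp$. Both averages converge to $|\partial_{e^\perp}u|$ in $L^1_{\rm loc}$ as $y\to0$. Therefore

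$$
\limsup_n\Big|\int\chi\,\mathbf q_n\cdot e\Big|\le\int\chi\,\big(|\partial_{e^\perp}u|+C\delta\big).
$$

Thus $(\mathbf q_n)$ is bounded in $\mathcal D'$, and a subsequence converges to some $\mathbf q$. Since $\delta$ is arbitrarily small, $\mathbf q\in L^1_{\rm loc}$ and

$$
|\mathbf q\cdot e|\le|\partial_{e^\perp}u|\quad\text{a.e., for every }e .
$$

Using a countable dense set of directions, we conclude that $\mathbf q=-\lambda\nabla^\perp u$ with $|\lambda|\le1$. Consequently

$$
\nu_n\to1+\operatorname{div}(\lambda\nabla u)=\sigma-\operatorname{div}Y,\qquad Y:=(1-\lambda)\nabla u .
$$

This field $Y$ satisfies (c). ∎

### 4.5. Regions without vortices

Nonpositive limit vorticity means $\operatorname{div}Y\ge\sigma$. We draw a global consequence of this inequality, and then a local one.

**Proposition 4.4 (Global rigidity).** *Let $(u,Y)$ be admissible.*

*(i) If $\operatorname{div}Y\ge0$ in $\Omega_\infty\setminus Z$ for a finite set $Z$, then $Y=0$.*

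*(ii) If $\Omega_\infty=W_\beta$ and $\operatorname{div}Y\ge\sigma$, then $\beta=\pi$ and $u=-d^2/2$.*

*Proof.* (i) Let $0\le\chi_0\le1$ be Lipschitz with compact support in $\mathbb R^2\setminus Z$, and put $\chi=\chi_0\eta_\delta$. By Lemma A.3,

$$
\int\chi^2e^u\theta|\nabla u|^2\le2\int\chi e^u\theta|\nabla u||\nabla\chi| .
$$

The contribution of $\nabla\eta_\delta$ is $O(\delta)$ by (3.4). Apply Young's inequality to the remaining term and let $\delta\to0$. This gives

$$
\int_{\Omega_\infty}\chi_0^2e^u\theta|\nabla u|^2\le8\int_{\Omega_\infty}e^{-cd^2}|\nabla\chi_0|^2 .
$$

A logarithmic cutoff near $Z$ makes an arbitrarily small contribution to the right side. In a sector, a cutoff at distance $L$ from the vertex contributes $O(1/L)$, because the weight is concentrated along the two sides. Hence $\theta|\nabla u|^2=0$ almost everywhere, and $Y=0$.

(ii) By (i), $Y=0$, so $\sigma=0$ and $\Delta u=-1$ in $W_\beta$. Let $t_1$ be the signed distance to the line containing the first side. The function $u+t_1^2/2$ is harmonic. By (3.5), its extension by zero across the first side is harmonic as well, so it vanishes throughout $W_\beta$. The same argument for the second side gives $t_1^2=t_2^2$ on $W_\beta$. The two sides therefore lie on one line, and $\beta=\pi$. ∎

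**Proposition 4.5 (Local rigidity).** *Let $(u,Y)$ be admissible on $\Omega$, and let $y_0\in\partial\Omega\setminus\Sigma$. If $\operatorname{div}Y\ge\sigma$ in $\Omega$ near $y_0$, then $\sigma=0$ near $y_0$.*

*Proof.* Use boundary coordinates $(s,t)$ near $y_0$, where $s$ is the arclength from $y_0$ and $t=d$. Put

$$
I(x)=\int_{B(x,t/2)}\frac{d\sigma(x')}{|x-x'|}.
$$

*Step 1: flatness.* For every $\eta>0$ and almost every $x\in\Omega$ close enough to $y_0$,

$$
\sigma\big(B(x,t/2)\big)\le\eta t^2,\qquad |\nabla u+t\nabla t|\le\eta t+I . \tag{4.9}
$$

To prove this, take any sequence $x_k\to y_0$, and blow up at the nearest boundary points with scale $t(x_k)$. Every limit is admissible on a half-plane and satisfies $\operatorname{div}Y\ge\sigma$. By Proposition 4.4(ii), the limit is $-t^2/2$, and the rescaled measures tend to zero on compact sets. This gives the first bound.

Next, subtract from $u$ the logarithmic potential of the restriction of $\sigma$ to $B(x_k,t(x_k)/2)$. After rescaling, the remainder has Laplacian $-1$ in this disc and tends to $-t^2/2$ in $L^1$. Its gradient at the center therefore converges. The gradient of the subtracted potential at $x_k$ is bounded by $I(x_k)$. This gives the second bound.

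*Step 2: a flux inequality.* Fix a small $\eta\le1/4$. Let $g=t+|s|/2$ and $T_a=\{x\in\Omega:g<a\}$, for $a$ small. We have $|\nabla g|\le6/5$ and $\nabla g\cdot\nabla t=1$.

Where $I\le t/4$, (4.9) gives $\nabla u\cdot\nabla g<0$. Where $I>t/4$, it gives $|\nabla u|\le CI$. Test $\operatorname{div}Y\ge\sigma$ with $(a-g)_+\eta_\delta$ and let $\delta\to0$, using (3.4). We obtain

$$
\int(a-g)_+\,d\sigma\le\int_{T_a}\theta\,\nabla u\cdot\nabla g\le C\int_{T_a\cap\{I>t/4\}}I . \tag{4.10}
$$

*Step 3: iteration.* Fix $a_0$ so small that Steps 1 and 2 apply on $T_{4a_0}$. Set

$$
a_{-1}=2a_0,\qquad a_k=\tfrac12a_0(1+2^{-k})\quad(k\ge0),\qquad m_k=\sigma(T_{a_k}).
$$

Summing (4.9) over Whitney squares gives $m_0\le m_{-1}\le m_*:=C\eta a_0^2$. We show by induction that $m_k\le8^{-k}m_*$.

Assume this up to the index $k\ge0$, and let $a=(a_k+a_{k+1})/2$. For $x\in T_a$, the disc $B(x,t/2)$ lies in $T_{a_{-1}}$. Split $I=I'+I''$, where $I'$ is the contribution of $T_{a_k}$.

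If a point $x'$ of this disc lies in $T_{a_j}\setminus T_{a_{j+1}}$ with $-1\le j<k$, then $t/2\ge|x-x'|\ge c2^{-j}a_0$. Hence, for small $\eta$,

$$
\frac{I''(x)}t\le C\sum_{j=-1}^{k-1}\frac{4^jm_j}{a_0^2}\le C\eta\le\frac18 .
$$

Thus $I'>t/8$ and $I\le2I'$ on $T_a\cap\{I>t/4\}$.

Let $Q$ be a Whitney square of side $l$. Let $m_Q$ be the mass of $\sigma$ in $T_{a_k}\cap\bigcup_{x\in Q}B(x,t(x)/2)$. For $E\subset Q$ we have $\int_EI'\le Cm_Q|E|^{1/2}$. For $E=Q\cap\{I'>t/8\}$, this gives first $|E|^{1/2}\le Cm_Q/l$, and then

$$
\int_EI'\le Cm_Q^2/l\le Cm_Q^{3/2}.
$$

The last step uses $m_Q\le Cl^2$, which follows from (3.3). The enlarged squares have bounded overlap, so $\sum_Qm_Q^{3/2}\le Cm_k^{3/2}$.

Since $a-a_{k+1}=2^{-k-3}a_0$, (4.10) now yields

$$
m_{k+1}\le C2^ka_0^{-1}m_k^{3/2}\le C\eta^{1/2}\,2^k8^{-k/2}\,m_k\le m_k/8
$$

for small $\eta$. This completes the induction, and $\sigma(T_{a_0/2})=0$. ∎

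### 4.6. Completion of the proofs

*Proof of Theorem 2.4.* Part (i) consists of Propositions 4.1 and 4.2. Part (ii) follows from Proposition 4.3 with $\ell_n=1$, together with (3.5). ∎

*Proof of Theorem 2.1.* Suppose the claim fails. Then there are a corner $y$ of angle $\beta$, numbers $c_n\to0$, and radii $\varepsilon_n/c_n\le r_n\le c_n$, such that suitable minimizers satisfy

$$
\mathcal N_{\varepsilon_n}\big(B(y,r_n)\big)<c_nr_n^2/\varepsilon_n^2 .
$$

Rescale around $y$ by $\ell_n=c_n^{1/4}r_n$. Then $\ell_n\to0$, $N\ge c_n^{-3/2}\to\infty$ and $r_n/\ell_n\to\infty$. For $\phi\in C_c^\infty(W_\beta)$ with $0\le\phi\le1$ and large $n$,

$$
\langle\nu_n,\phi\rangle\le\frac{2\pi}N\,\mathcal N_{\varepsilon_n}\big(B(y,r_n)\big)\le2\pi c_n^{1/2}\to0 .
$$

Proposition 4.3 therefore produces an admissible pair on $W_\beta$ with $\operatorname{div}Y\ge\sigma$. Proposition 4.4(ii) gives $\beta=\pi$, a contradiction. ∎

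*Proof of Theorem 2.2.* For $y\in\Sigma$, the claim follows from Theorem 2.1. Let $y\notin\Sigma$, and suppose that the lower limit is zero. Along a subsequence, Proposition 4.3 gives an admissible pair on $\Omega$ with $\operatorname{div}Y\ge\sigma$ near $y$.

By Proposition 4.5, $\Delta u=-1$ near $y$. Property (b) and interior estimates give $|\nabla u|\le Cd$ there. The function

$$
S(z)=\bar z+4\partial_zu
$$

is thus holomorphic in $\Omega$ near $y$, continuous up to the boundary, and equal to $\bar z$ on it.

Let $\Phi$ map the unit disc conformally onto $\Omega$. Near $\Phi^{-1}(y)$, the formula $\overline{S(\Phi(1/\bar w))}$ extends $\Phi$ holomorphically across the unit circle. Since $\partial\Omega$ is smooth near $y$, the Kellogg–Warschawski theorem [Po] gives $\Phi'\ne0$ there. So $\partial\Omega$ is an analytic arc near $y$, contrary to the hypothesis. ∎

*Proof of Theorem 2.3.* Proposition 4.3 gives an admissible pair with $\operatorname{div}Y\ge\sigma$ in $\Omega\setminus Z$. By Proposition 4.4(i), $Y=0$, so $\sigma$ is carried by $Z$. Then (3.5) reads

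$$
\Delta u=\sum_im_i\delta_{a_i}-1_\Omega\quad\text{in }\mathbb R^2 .
$$

Testing with $H$ gives the quadrature identity.

For $k=1$ we use the classical comparison argument [Sa]. We have $m_1=|\Omega|$. Let $\mathbb B=B(a_1,R)$ have area $|\Omega|$, and define

$$
u_{\mathbb B}=\frac{R^2}2\log\frac{|x-a_1|}R+\frac{R^2-|x-a_1|^2}4\quad\text{in }\mathbb B,\qquad u_{\mathbb B}=0\quad\text{outside }\mathbb B .
$$

Then $u_{\mathbb B}\le0$. The difference $w=u-u_{\mathbb B}$ solves $\Delta w=1_{\mathbb B}-1_\Omega$, so it is continuous.

The function $w$ is superharmonic in $\Omega$ and nonnegative outside $\Omega$, hence $w\ge0$. It is also subharmonic in $\mathbb B$ and nonpositive outside $\mathbb B$, hence $w\le0$. Therefore $w=0$ and $\Omega=\mathbb B$. ∎

## Appendix A. Useful Estimates

### A.1. A Carleman inequality

**Lemma A.1.** *Let $D=\nabla+i\mathbf A$ and $h=\operatorname{curl}\mathbf A$, with $\mathbf A$ smooth on an open set. Let $\varphi$ be a smooth real function with $\Delta\varphi\ge|h|+k$ there, for some $k>0$. Then every $v\in C_c^\infty$ satisfies*

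$$
\max\Big\{2k\,\|e^\varphi v\|_2,\ \sqrt{2k}\,\big\||\nabla\varphi|e^\varphi v\big\|_2\Big\}\le\|e^\varphi D^2v\|_2+\|he^\varphi v\|_2 .
$$

*Proof.* Let $w=e^\varphi v$ and $Z_\pm=e^\varphi(D_1\pm iD_2)e^{-\varphi}$. Direct computation gives

$$
[Z_\pm^*,Z_\pm]=2(\Delta\varphi\pm h),\qquad Z_\mp Z_\pm=e^\varphi D^2e^{-\varphi}\mp h,\qquad Z_+^*+Z_-=-2(\partial_1-i\partial_2)\varphi .
$$

The first identity implies $\|Z_\pm w\|^2\ge\|Z_\pm^*w\|^2+2k\|w\|^2$. Applying it also to $Z_\pm w$, we get

$$
2k\|w\|\le\sqrt{2k}\,\|Z_\pm w\|\le\|Z_\mp Z_\pm w\| .
$$

By the second identity, the last norm is at most the right side of the claim. The third identity gives $2\||\nabla\varphi|w\|\le\|Z_+w\|+\|Z_-w\|$, which completes the proof. ∎

### A.2. Holomorphic functions near the real axis

**Lemma A.2.** *Let $F\not\equiv0$ be holomorphic in $\{|z|<2r\}$, with $U:=\log|F|\le M$, and let $x_1\in[-r,r]$.*

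*(i) For $|y|\le r$,*

$$
\frac1{2r}\int_{-r}^r\big(M-U(x+iy)\big)dx\le C\big(M-U(x_1)\big).
$$

*(ii) For $0\le\chi\in C_c^\infty(-r,r)$ and $0<y\le r$,*

$$
\Big|\int\chi\operatorname{Im}\frac{F'}F\Big|\le\frac1y\max_\pm\int\chi(x)\big(U(x\pm iy)-U(x)\big)dx+Cyr\|\chi''\|_\infty\big(M-U(x_1)\big).
$$

*Proof.* (i) The function $M-U$ is the sum of a nonnegative harmonic function and the Green potential of a nonnegative measure. Harnack's inequality handles the first term. For a pole $\zeta$, the mean of the Green function over the segment is at most $C(2r-|\zeta|)/r$. Its value at $x_1$ is at least $c(2r-|\zeta|)/r$. This handles the second term.

(ii) Let $\Lambda(y)=\int\chi(x)U(x+iy)\,dx$. Subharmonicity and (i) give, in the sense of distributions,

$$
\Lambda''\ge-\int\chi''(U-M)\,dx\ge-Cr\|\chi''\|_\infty\big(M-U(x_1)\big).
$$

Factoring out the real zeros $a$ of $F$, counted with multiplicity, we find

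$$
\Lambda'(0^\pm)=-\int\chi\operatorname{Im}\frac{F'}F\pm\pi\sum_a\chi(a).
$$

Thus $-\int\chi\operatorname{Im}(F'/F)$ lies between the two one-sided derivatives. Semiconvexity bounds these by the difference quotients of $\Lambda$ at $\pm y$, up to the stated error. ∎

### A.3. A test function

**Lemma A.3.** *On an open planar set, let $u\le0$ satisfy $\Delta u\ge-1$, and let $Y$ satisfy $|Y|\le2|\nabla u|$ and $\operatorname{div}Y\ge0$. Then $e^u|\nabla u|^2\in L^1_{\rm loc}$, and*

$$
\int Y\cdot\nabla(\chi^2e^u)\le0
$$

*for every compactly supported Lipschitz function $\chi$.*

*Proof.* The mollifications $u_\rho$ of $u$ satisfy $e^{u_\rho}|\nabla u_\rho|^2\le\Delta e^{u_\rho}+1$. Integrating against a cutoff proves the first claim. Hence $\phi=\chi^2e^u$ belongs to $H^1\cap L^\infty$, and $Y\cdot\nabla\phi$ is integrable.

By Lipschitz approximation of Sobolev functions [EG, §6.6], there are $\phi_k$ with $|\nabla\phi_k|\le Ck$ such that the sets $E_k=\{\phi_k\ne\phi\}$ satisfy $k^2|E_k|\to0$. After truncating and multiplying by a fixed cutoff, we may assume that the $\phi_k$ are nonnegative and have a common compact support. Then $\int Y\cdot\nabla\phi_k\le0$.

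The Riesz decomposition gives $\int_E|\nabla u|\le C|E|^{1/2}$ for subsets $E$ of a fixed compact set. Therefore

$$
\int_{E_k}|Y||\nabla\phi_k|\le Ck|E_k|^{1/2}\to0 .
$$

Outside $E_k$ we have $\nabla\phi_k=\nabla\phi$ almost everywhere. Letting $k\to\infty$ proves the claim. ∎

## References

[BNF] V. Bonnaillie-Noël, S. Fournais, Superconductivity in domains with corners, *Rev. Math. Phys.* 19 (2007).

[BPS] E. Blåsten, L. Päivärinta, J. Sylvester, Corners always scatter, *Comm. Math. Phys.* 331 (2014).

[BPT] P. Bauman, D. Phillips, Q. Tang, Stable nucleation for the Ginzburg–Landau system with an applied magnetic field, *Arch. Ration. Mech. Anal.* 142 (1998).

[BS] A. Bernoff, P. Sternberg, Onset of superconductivity in decreasing fields for general domains, *J. Math. Phys.* 39 (1998).

[CG1] M. Correggi, E.L. Giacomelli, Surface superconductivity in presence of corners, *Rev. Math. Phys.* 29 (2017).

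[CG2] M. Correggi, E.L. Giacomelli, Effects of corners in surface superconductivity, *Calc. Var. Partial Differential Equations* 60 (2021).

[CG3] M. Correggi, E.L. Giacomelli, Almost flat angles in surface superconductivity, *Nonlinearity* 34 (2021).

[CGK] M. Correggi, E.L. Giacomelli, A. Kachmar, On the Ginzburg–Landau energy of corners, arXiv:2403.11286.

[Ch] L.F. Chibotaru, A. Ceulemans, V. Bruyndoncx, V.V. Moshchalkov, Symmetry-induced formation of antivortices in mesoscopic superconductors, *Nature* 408 (2000).

[CR1] M. Correggi, N. Rougerie, On the Ginzburg–Landau functional in the surface superconductivity regime, *Comm. Math. Phys.* 332 (2014).

[CR2] M. Correggi, N. Rougerie, Boundary behavior of the Ginzburg–Landau order parameter in the surface superconductivity regime, *Arch. Ration. Mech. Anal.* 219 (2016).

[DF] H. Donnelly, C. Fefferman, Nodal sets of eigenfunctions on Riemannian manifolds, *Invent. Math.* 93 (1988).

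[DM] G. Dal Maso, *An Introduction to Γ-Convergence*, Birkhäuser, 1993.

[EG] L.C. Evans, R.F. Gariepy, *Measure Theory and Fine Properties of Functions*, CRC Press, 1992.

[Er] L. Erdős, Gaussian decay of the magnetic eigenfunctions, *Geom. Funct. Anal.* 6 (1996).

[FH] S. Fournais, B. Helffer, *Spectral Methods in Surface Superconductivity*, Birkhäuser, 2010.

[Gu] B. Gustafsson, On mother bodies of convex polyhedra, *SIAM J. Math. Anal.* 29 (1998).

[KS] A. Kachmar, M. Sundqvist, Bound states for the magnetic Neumann Laplacian in planar sectors, arXiv:2607.12600.

[Le] H. Lewy, Neuer Beweis des analytischen Charakters der Lösungen elliptischer Differentialgleichungen, *Math. Ann.* 101 (1929).

[Mo] C.B. Morrey, On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations I, *Amer. J. Math.* 80 (1958).

[Na] S. Nakamura, Gaussian decay estimates for the eigenfunctions of magnetic Schrödinger operators, *Comm. Partial Differential Equations* 21 (1996).

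[Pa] X.-B. Pan, Surface superconductivity in applied magnetic fields above $H_{C_2}$, *Comm. Math. Phys.* 228 (2002).

[Po] Ch. Pommerenke, *Boundary Behaviour of Conformal Maps*, Springer, 1992.

[Sa] M. Sakai, *Quadrature Domains*, Lecture Notes in Math. 934, Springer, 1982.

[SaSh] M. Salo, H. Shahgholian, Free boundary methods and non-scattering phenomena, *Res. Math. Sci.* 8 (2021).

[SS] E. Sandier, S. Serfaty, *Vortices in the Magnetic Ginzburg–Landau Model*, Birkhäuser, 2007.

[Ze] S. Zelditch, Complex zeros of real ergodic eigenfunctions, *Invent. Math.* 167 (2007).
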